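\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newproof{proof}{Proof}

\begin{document}
\begin{frontmatter}
\title{A delay-equation approach to the gelation exponent problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We rewrite Smoluchowski's coagulation equation with the gelling kernel $xy^\lambda+x^\lambda y$, $0<\lambda<1$, as an equation with one-sided memory. This allows us to prove the scaling hypothesis at the gel point for every $\lambda$. Up to scaling, there is exactly one self-similar profile with finite second moment, and it attracts all solutions with finite mass and second moment. Its exponent is strictly smaller than the value predicted by the classical scaling theory. We also find all the other profiles and their domains of attraction.
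\end{abstract}
\end{frontmatter}

\section{Introduction and main results}
How solutions of Smoluchowski's coagulation equation
\begin{equation}\label{SE}
\partial_tf(t,x)=\frac12\int_0^xK(y,x-y)f(t,y)f(t,x-y)dy-f(t,x)\int_0^\infty K(x,y)f(t,y)dy
\end{equation}
behave near the gel point is a long-standing question \cite{HEZ,Ley}. For the usual homogeneous kernels of degree $\gamma\in(1,2]$, mass conservation fails after a finite time $T$ \cite{EMP,Jeon}. The scaling theory \cite{vDE,HEZ} predicts that, for large clusters and $t\uparrow T$,
$$
f(t,x)\approx L^{-\tau}F(x/L),\qquad L\sim(T-t)^{-1/(1+\gamma-\tau)},\qquad f(T,x)\sim x^{-\tau},
$$
with a universal profile $F$ and with $\tau=(3+\gamma)/2$. For the solvable kernel $K=xy$, Menon and Pego \cite{MP} proved convergence to self-similar form and characterized all domains of attraction. For other kernels, the computations of Lee \cite{Lee} and the perturbative analysis of $(xy)^{1-\varepsilon}$ by Breschi and Fontelos \cite{BF} indicate that the predicted value of $\tau$ is wrong. Like the speed of a front, $\tau$ has to be found together with the profile.

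The rigorous theory for non-solvable kernels mostly concerns the non-gelling range $\gamma<1$. There, profiles exist \cite{EMR,FL05,NV}, uniqueness is known for inverse power kernels \cite{Lau} and near the constant kernel \cite{NTV}, partial uniqueness was obtained in \cite{CM}, and convergence holds near the constant kernel \cite{CT}. Domains of attraction have been characterized only in the solvable cases, cf. \cite{FK}. We know of no published proof, for a non-solvable gelling kernel, that $\tau$ is unique or that solutions approach a self-similar form.

In the present work, we prove both statements, without any smallness assumption, for
$$
K(x,y)=xy^\lambda+x^\lambda y,\qquad 0<\lambda<1,\qquad \gamma=1+\lambda .
$$
This family joins the additive kernel to the multiplicative one and covers all degrees $\gamma\in(1,2)$. Our starting point is the idea by which Solar and Trofimchuk \cite{ST} proved the uniqueness of non-monotone semi-wavefronts in delayed reaction-diffusion equations. When the memory of a profile equation is one-sided, two solutions need only be ordered on an initial half-line: this suffices to get a sign at an extremum of their weighted difference. In the remaining case the difference is a small solution, and it vanishes. We show that the gelling profiles solve a delay equation in a suitable variable, and we use these two arguments in Lemmas \ref{cross} and \ref{small}. The first is combined with sliding \cite{BN}; the second has a counterpart for non-gelling kernels in \cite{CM}. Convergence then follows from a maximum principle for a quantity that plays the role of the steepness of a front in \cite{KPP}.

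We use the following terminology. Let $\cM$ be the set of non-zero non-negative measures $\mu$ on $(0,\infty)$ such that $\nu:=x^\gamma\mu$ has finite total mass $M$. Narrow convergence means convergence against bounded continuous functions on $(0,\infty)$. For $p>0$, set
$$
\Phi(p)=\int(e^{-px}-1+px)\mu(dx),\qquad \psi=\Phi',\qquad H(p)=\int(1-e^{-px})x^\lambda\mu(dx).
$$
Testing (\ref{SE}) against $e^{-px}-1+px$ gives
\begin{equation}\label{eq}
\partial_t\Phi=\psi H .
\end{equation}
A \emph{solution} is a family $\mu_t\in\cM$ which satisfies (\ref{eq}) and for which $\nu_t$ is narrowly continuous. This includes the discrete coagulation equation. By \cite{FL06}, each $\mu_0\in\cM$ generates a solution which can be continued as long as $M(t)$ stays bounded. We call it \emph{maximal} and denote its lifespan by $T$; we will see that $T<\infty$.

The \emph{size} $\ell$ of $\mu$ is defined by $\int e^{-x/\ell}\nu(dx)=M/2$, and its \emph{shape} $\pi$ is the law of $x/\ell$ under $\nu/M$. We say that $\mu$ has \emph{index} $\rho\in(0,1]$ if $\psi$ is regularly varying at $0$ with index $\rho$. Equivalently, $\int_0^xy^2\mu(dy)$ is regularly varying at $\infty$ with index $1-\rho$ (see \cite[Chapter 1]{BGT} for all the facts on regular variation used below). In particular, a finite second moment gives $\rho=1$. Finally, $\mu\in\cM$ is a \emph{profile with exponent} $\tau$ if
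\begin{equation}\label{prof}
p\psi-(\tau-1)\Phi=\psi H .
\end{equation}
This means that $L^{1-\tau}\Phi(Lp)$ solves (\ref{eq}) when $\dot L=L^{2+\gamma-\tau}$. For densities, this is the solution $L^{-\tau}F(x/L)$.

\begin{thm}\label{main}
Let $0<\lambda<1$. For each $\rho\in(\lambda,1]$ there is a profile $\mu^\rho$ of index $\rho$, with exponent $\tau=\tau(\lambda,\rho)\in(2,1+\gamma)$, such that every maximal solution whose initial datum has index $\rho$ satisfies, as $t\uparrow T$:

(i) the shape $\pi_t$ converges narrowly to the shape of $\mu^\rho$;

(ii) $\displaystyle (T-t)\frac{\dot\ell}{\ell}\to\frac1{1+\gamma-\tau}$ \ and \ $\displaystyle (T-t)M\to\frac{2+\rho-\tau}{(1+\rho)(1+\gamma-\tau)}$;

(iii) $\mu_t$ converges vaguely to a measure $\mu_T$, and $\int_x^\infty y\,\mu_T(dy)$ is regularly varying at $\infty$ with index $2-\tau$.

\noindent Conversely, if the shape of a maximal solution converges narrowly to a probability measure on $(0,\infty)$, then its initial datum has an index $\rho\in(\lambda,1]$.
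\end{thm}

\begin{corollary}
Up to a dilation of $x^\gamma\mu$, the measures $\mu^\rho$, $\lambda<\rho\le1$, are the only profiles. Exactly one of them, $\mu^1$, has finite second moment.
\end{corollary}
\begin{proof}
By Lemma \ref{index} below, a profile has an index $\rho\in(\lambda,1]$ and generates a maximal solution of constant shape. Then (i) determines its shape, and (ii) determines its exponent, and hence $M$. A finite second moment forces $\rho=1$. That $\mu^1$ has one is seen in the proof of Lemma \ref{ends}. \hfill$\square$
\end{proof}

To compare $\tau(\lambda,1)$ with the classical prediction, we need the following estimate, which is proved in the appendix.

\begin{lemma}\label{anom}
Let $\tau=\tau(\lambda,1)$. For each $b\in(0,\lambda/2]$,
$$
\frac{\tau-2}{\tau-1}\le\bar a(b):=\frac{b^2}{(1+b)(\lambda-b)}\left(\frac{1-2b}{1-\lambda}\right)^{1/b-2}.
$$
Consequently, $\tau(\lambda,1)<(3+\gamma)/2$ for every $\lambda\in(0,1)$.
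\end{lemma}
For instance, if $\lambda=1/2$, the choice $b=1/5$ gives $\tau<2.238$, while $(3+\gamma)/2=2.25$.

\begin{corollary}\label{gel}
Suppose that $\mu_0\ne0$ has finite mass and finite second moment. Then $T$ is the gel time: mass is conserved on $[0,T)$, and no mass-conserving continuation beyond $T$ exists. Moreover, (i)--(iii) hold with $\rho=1$ and with an exponent which is independent of $\mu_0$ and satisfies $2<\tau<(3+\gamma)/2$.
\end{corollary}
\begin{proof}
Only the assertions about the mass $M_1=\lim_{p\to\infty}\Phi/p$ need proof. We have $0\le\partial_t\log\Phi\le2H/p\le2M$, and $H/p\to0$ as $p\to\infty$. Hence $M_1$ is constant on $[0,T)$.

A mass-conserving continuation to $[0,T']$, $T'>T$, still satisfies the integrated form of (\ref{eq}), and $\Phi\le pM_1$. We argue as in \cite{EMP}. Since $\psi H\ge(\int x^{\gamma/2}(1-e^{-px})\mu)^2$, taking $p=1/R$ gives
$$
\int_T^{T'}\Big(\int_{[R,2R)}x^k\mu_t(dx)\Big)^2dt\le CR^{2k-\gamma-1}.
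$$
By Lemma \ref{anom}, we can choose $k\in(\tau-1,(1+\gamma)/2)$. Summing the square roots over $R=2^j$, we find that $\int x^k\mu_t<\infty$ for almost every $t\in(T,T')$. For such $t$, $\Phi(t,p)=O(p^k)$ as $p\to0$. However, $\Phi$ increases with $t$, and by (iii) $\Phi(T-,p)\ge p^{\tau-1+o(1)}$, a contradiction. \hfill$\square$
\end{proof}
Corollary \ref{gel} applies, in particular, to the discrete equation with monodisperse initial data. Note that we obtain the power laws up to slowly varying factors, and that we do not have a closed formula for $\tau$.

\section{Proof of Theorem \ref{main}}
The argument has six parts. Primes denote derivatives in $p$, and $c,C$ are positive constants which may change from line to line.

\subsection{Reduction to an equation with one-sided memory.}
For $\mu\in\cM$ put $m=x\mu$, so that $\psi=\int(1-e^{-px})m(dx)$, and define
$$
N=H'=\int e^{-px}\nu(dx),\quad G=M-N,\quad W=\Phi/\psi,\quad A=\psi W^{-\lambda},
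$$
$$
\omega=1-W'=\Phi\psi'/\psi^2,\qquad \alpha=\omega-N\omega'/N' .
$$
Thus $\alpha$ is the intercept of the tangent to the curve $(N,\omega)$. The map $p\mapsto z=\Phi(p)$ is an analytic diffeomorphism of $(0,\infty)$. We regard all these quantities also as functions of $z$, and write $u(z)$ for $\psi$. Then
$$
z\partial_z=W\partial_p,\qquad \omega=z\partial_z\log u,\qquad A=u^\gamma z^{-\lambda},\qquad p=\int_0^z\frac{dy}{u(y)} .
$$
For $\Lambda,k>0$, the \emph{rescaling} $\Phi\mapsto k\Phi((\Lambda/k)^{1/\gamma}p)$ preserves the shape. It turns $A,N,G$ into $\Lambda A(z/k)$, $\Lambda N(z/k)$, $\Lambda G(z/k)$, and $\omega,\alpha$ into $\omega(z/k)$, $\alpha(z/k)$.

The concavity of $\psi$ and the inequalities $1-e^{-y}\le y^\lambda$, $ye^{-y}\le1-e^{-y}$, $y^2e^{-y}\le2(1-e^{-y})$ give
\begin{equation}\label{el1}
p/2\le W\le p,\qquad 0<\omega\le1/2,\qquad A/2\le p^{-\lambda}\psi\le\min\{A,M\},
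\end{equation}
\begin{equation}\label{el2}
0<z\partial_zG=W|N'|\le\min\{G,2A\},\qquad |(z\partial_z)^2G|\le3G,
\end{equation}
\begin{equation}\label{el3}
z\partial_z\omega=\omega(1-2\omega)+W^2\psi''/\psi\in[-2,1].
\end{equation}
Also, $A\to0$ as $p\to\infty$. If $\omega(0+)=\omega_0>0$ exists, then $p\psi'/\psi=\omega p/W\to\omega_0/(1-\omega_0)$, so that $\mu$ has index $\omega_0/(1-\omega_0)$.

With $c_\lambda=\lambda/\Gamma(1-\lambda)$, consider the one-sided operator
$$
\cL f(p)=c_\lambda\int_p^\infty\frac{f(q)-f(p)}{(q-p)^{1+\lambda}}dq,\qquad \cL e^{-px}=-x^\lambda e^{-px}.
$$
We have $N=\cL\psi$ and $N'=\cL\psi'$. An integration by parts yields
\begin{equation}\label{Nz}
N=\frac{c_\lambda}{\lambda}\int_p^\infty\frac{\psi'(q)\,dq}{(q-p)^\lambda}=\frac{c_\lambda}\lambda\int_z^\infty\omega(y)u(y)\Big(\int_z^y\frac{dr}{u(r)}\Big)^{-\lambda}\frac{dy}y .
\end{equation}
Equation (\ref{prof}) reads $(\tau-1)W=p-H$. Since $H=o(p)$ at $\infty$, it implies $\tau\ge2$, and it is equivalent to
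\begin{equation}\label{line}
\omega=a+\frac N{\tau-1},\qquad a=\frac{\tau-2}{\tau-1}.
\end{equation}
By (\ref{Nz}), this is an autonomous delay equation for $u$ in the variable $-\log z$, up to an explicit exponential factor. The `past' of a point $z$ is the half-line $[z,\infty)$.

If $f=F'$ and $F$ is a linear combination of $1,p,W,H$, set
$$
\cT f=\cL\big((\psi F)'\big)-FN' .
$$
This does not depend on the choice of the primitive $F$. Here $(\psi F)'=O(\psi)$ at infinity and its first two derivatives are bounded there, so $\cL$ can be applied and commutes with $\partial_p$. By (\ref{Nz}), $\cL(p\psi')=pN'+\lambda N$. Taking $F=p$ and $F=p-W$, we obtain
\begin{equation}\label{T}
\cT1=\gamma N,\qquad \cT\omega=\lambda N+WN' .
\end{equation}

\begin{lemma}\label{Q}
Let $Q=\cT N$. For each $p\ge0$, $Q(p)$ is the integral of a bounded continuous function against $\nu\otimes\nu$. There is $\delta=\delta(\lambda)\in(0,1)$ such that
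$$
Q(p)\le(\gamma-\delta)N^2,\qquad Q(0)-Q(p)\ge(\gamma N+\delta G)G,\qquad Q(0)\ge\delta M^2 .
$$
\end{lemma}
\begin{proof}
We have $Q=Q_1+Q_2$, where
$$
Q_1=\cL(\psi N)=\iint e^{-py}\big[(x+y)^\lambda e^{-px}-y^\lambda\big]x^{-\lambda}\,\nu(dx)\nu(dy),
$$
$$
Q_2=\cL(\psi'H)-HN'=\iint e^{-p(x+y)}x^{1-\lambda}\frac{(x+y)^\lambda-x^\lambda}y\,\nu(dx)\nu(dy).
$$
Both integrands are bounded. Put $\Psi(y)=\int((x+y)^\lambda-y^\lambda)m(dx)$. Then $Q_1(0)=\int\Psi\,d\nu$ and $Q_1(p)\le\int e^{-py}\Psi\,d\nu-NG$. The quotient $((x+y)^\lambda-y^\lambda)/x^\lambda\in(0,1)$ increases with $x/y$. So, with $2\delta=\min\{2^\lambda-1,2-2^\lambda\}$,
$$
2\delta\,\nu([y,\infty))\le\Psi(y)\le M-2\delta\,\nu((0,y]).
$$
For $0\le h\le1$, the integrals of $h(y)$ against $\nu\otimes\nu$ over $\{x\le y\}$ and over $\{x\ge y\}$ are each at least $\frac12(\int h\,d\nu)^2$. Hence $\int e^{-py}\Psi d\nu\le MN-\delta N^2$ and $\int(1-e^{-py})\Psi d\nu\ge\delta G^2$. It follows that
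$$
Q_1\le(1-\delta)N^2,\qquad Q_1(0)-Q_1(p)\ge NG+\delta G^2,\qquad Q_1(0)\ge\delta M^2.
$$
Next, $x^{1-\lambda}((x+y)^\lambda-x^\lambda)/y$ lies between $\lambda x/(x+y)$ and $\lambda$. Therefore $0\le Q_2\le\lambda N^2$ and, by symmetry, $Q_2(0)-Q_2(p)\ge\frac\lambda2(M^2-N^2)\ge\lambda NG$. \hfill$\square$
\end{proof}

For a solution of (\ref{eq}), $\Phi$, $H$ and their $p$-derivatives are jointly continuous, and $|\partial_t\psi|=|(\psi H)'|\le2M\psi$. Since $c_\lambda\int_0^\infty\psi\,q^{-1-\lambda}dq=M$, Fubini's theorem allows us to apply $\cL$ to $\partial_t\psi$. This gives
\begin{equation}\label{Mdot}
\partial_tN=Q+HN',\qquad \delta M^2\le\dot M=Q(0)\le(\gamma-\delta)M^2 .
\end{equation}
In particular, $\omega$, $N$ and $\alpha$ are $C^1$ in $(t,p)$. For a maximal solution, $T<\infty$, $M(T-)=\infty$ and $\int_0^TM\,dt=\infty$.

\begin{lemma}\label{index}
Each profile has an index $\rho\in(\lambda,1]$. Moreover, $\tau<1+\gamma$ and $M=(2+\rho-\tau)/(1+\rho)$.
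\end{lemma}
\begin{proof}
By (\ref{line}), $\omega(0+)=a+M/(\tau-1)\in(0,1/2]$. This gives the index and the formula for $M$. For the solution $L^{1-\tau}\Phi(Lp)$ we have $\dot M=(1+\gamma-\tau)M$ when $L=1$. Thus (\ref{Mdot}) yields $0<1+\gamma-\tau<\gamma M$, and the last inequality is equivalent to $\rho>\lambda$. \hfill$\square$
\end{proof}

\subsection{Decay estimates and compactness.}
Given a maximal solution, set $g(t)=\exp\int_0^tM$ and $s=\int_0^tg^\gamma$, and replace $\Phi(t,p)$ by $\Phi(t,p/g)$. This does not change the shape, nor $\omega$ and $\alpha$ as functions of $z$. It divides $u$ by $g$, and $M,N,G,A$ by $g^\gamma$. By (\ref{Mdot}), $M\le M(0)g^\gamma$, so $s$ runs over $[0,\infty)$. Keeping the same letters, we obtain the \emph{normalized equation}
\begin{equation}\label{norm}
\partial_s\Phi=\psi\,(H-Mp).
\end{equation}
Let $D=\partial_s-(H-Mp)\partial_p$, which is the time derivative at fixed $z$. Every solution of (\ref{norm}) satisfies $Du=-Gu$. Arguing as for (\ref{Mdot}) and using (\ref{T}), we get
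\begin{equation}\label{ev}
DA=-\gamma GA,\qquad D\omega=-z\partial_zG=\cT\omega-\lambda N,\qquad DN=\cT N-\gamma MN,
\end{equation}
and $\partial_sM=Q(0)-\gamma M^2$. By Lemma \ref{Q},
\begin{equation}\label{in}
\partial_sM\le-\delta M^2,\qquad DN\le-(\gamma G+\delta N)N,\qquad DG\ge-(\gamma-\delta)G^2 .
\end{equation}
Equation (\ref{norm}) is invariant under the rescalings, provided that $s$ is replaced by $\Lambda s$.

\begin{lemma}\label{dec}
Consider a solution of (\ref{norm}) on $s>0$ for which $A_0(z):=A(0+,z)$ is finite. With $\epsilon=\delta/(\gamma-\delta)$ and $C=C(\lambda)$,
\begin{equation}\label{d1}
M\le\frac1{\delta s},\qquad N+A\le\frac Cs\,(sA_0(z))^{-\epsilon},
\end{equation}
\begin{equation}\label{d2}
G\le\bar G(z):=CA_0(z)+C\int_0^zA_0(y)\frac{dy}y,\qquad A_0e^{-\gamma s\bar G}\le A\le A_0 .
\end{equation}
\end{lemma}
\begin{proof}
The bound for $M$ follows from (\ref{in}). Fix $z$ and let $s_1=2e/(\delta A_0(z))$. Then $A(s_1)\le2M(s_1)\le A_0/e$, so that $\gamma\int_0^{s_1}G\,ds\ge1$. Hence $\gamma G\ge1/s_1$ at some time in $(0,s_1]$, and (\ref{in}) gives $1/G\le\gamma s_1+(\gamma-\delta)s$ for $s\ge s_1$. Since $D(N+A)\le-\gamma G(N+A)$, we obtain $N+A\le Cs_1^{-1}(s_1/s)^{1+\epsilon}$ for $s\ge s_1$. For $s\le s_1$ it is enough to use $N+A\le3M$.

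Writing $x^\lambda=c_\lambda\int_0^\infty(1-e^{-qx})q^{-1-\lambda}dq$ and using (\ref{el1}), we find that
$$
G\le c_\lambda\int_0^\infty\psi(\min\{p,q\})\frac{dq}{q^{1+\lambda}}\le CA(z)+C\int_0^zA(y)\frac{dy}y .
$$
Together with the first equation in (\ref{ev}), this proves (\ref{d2}). \hfill$\square$
\end{proof}

Fix $\rho\in(\lambda,1]$ and put
$$
\omega_0=\frac\rho{1+\rho},\qquad w=\gamma\omega_0-\lambda=\frac{\rho-\lambda}{1+\rho}>0 .
$$
Let $\cE$ be the set of all solutions of (\ref{norm}) on $s>0$ with $A_0(z)=z^w$. It is invariant under the rescalings with $\Lambda=k^w$, which leave $sz^w$ unchanged.

\begin{lemma}\label{comp}
Consider a sequence of solutions as in Lemma \ref{dec}. Suppose that $A_0^n(z)\to z^w$ for each $z$, and that $A_0^n(z)\le Cz^{w/2}$ for $z\le1$. Then, along a subsequence, $\nu^n_s$ converges narrowly for every $s>0$, and the limit belongs to $\cE$.
\end{lemma}
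\begin{proof}
By dominated convergence, $\bar G^n(z)\to Cz^w$. Let $s$ vary in a compact subset of $(0,\infty)$. For fixed $z$, the bounds (\ref{d2}) and $z/u\le p\le2z/u$ keep the corresponding $p$ in a compact subset of $(0,\infty)$. We have $\nu([1/p,\infty))\le2G$ and $\nu((0,1/p])\le3N$. Taking $z$ small in (\ref{d2}) and large in (\ref{d1}), we conclude that the measures $\nu^n_s$ are bounded and tight, uniformly in $s$. Also, $|\partial_s\Phi^n|\le(M^n)^2p^\gamma$. Since $\Phi$ determines $\nu$, a diagonal argument gives a narrowly continuous limit, which solves (\ref{norm}). The bounds $z^we^{-Csz^w}\le A\le z^w$ pass to the limit, so it belongs to $\cE$. \hfill$\square$
\end{proof}
In particular, $\cE$ is sequentially compact. Narrow convergence implies locally uniform convergence of $A,N,\omega,\alpha$ and of their $z$-derivatives.

Suppose now that $\mu_0$ has index $\rho$. Then $A_0$ is regularly varying at $0$ with index $w$. Rescale the normalized solution with the parameters $k$ and $\Lambda_k=1/A_0(1/k)$, so that
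\begin{equation}\label{resc}
A^k(s,z)=\Lambda_kA(\Lambda_ks,z/k).
\end{equation}
By Potter's bounds, Lemma \ref{comp} applies as $k\to\infty$. Such data exist: take a Dirac mass if $\rho=1$, and $x^{-2-\rho}1_{x>1}dx$ if $\rho<1$. Hence $\cE\ne\emptyset$.

\subsection{Asymptotic estimates at $z=0$ and $z=\infty$.}
Set $\sigma=w$ if $\rho<1$, and $\sigma=1/2$ if $\rho=1$.

\begin{lemma}\label{ends}
Uniformly on $\cE$, we have $c\le\omega<\omega_0$ and $|\alpha|\le C$ for all $s,z>0$. For $s=1$ and $z\le1$,
\begin{equation}\label{zero}
cz^\sigma\le z\partial_zG\le G\le Cz^\sigma,\qquad \omega_0-\omega+|z\partial_z\omega|\le Cz^\sigma .
\end{equation}
\end{lemma}
\begin{proof}
We have $\log A=w\log z-\gamma\int_0^sG$ and $G\le Cz^w$. By (\ref{el2}), we can differentiate twice under the integral sign:
\begin{equation}\label{om}
\omega=\omega_0-\int_0^sz\partial_zG\,ds',\qquad |z\partial_z\omega|\le3\int_0^sG\,ds' .
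\end{equation}
Let $\langle\cdot\rangle$ be the mean with respect to $xe^{-px}m(dx)/\psi'$. By Jensen's inequality, $|N'|/\psi'=\langle x^\lambda\rangle\le\langle x\rangle^\lambda$ and $e^{p\langle x\rangle/2}\le\psi'(p/2)/\psi'(p)\le2/\omega$. Therefore
$$
D\log(2/\omega)=\psi|N'|/\psi'\le2A\,(\log(2/\omega))^\lambda .
$$
By Lemma \ref{dec}, $\int_0^\infty A\,ds\le C$. Thus $\omega\ge c$.

In view of the scaling invariance, it is enough to bound $\alpha=\omega+N\,\partial_z\omega/\partial_zG$ at $s=1$. Let $z\ge1$. By (\ref{ev}) and (\ref{in}), $N/A$ decreases in time, and $N/A\le C$ at $s=z^{-w}$ by Lemma \ref{dec}. Hence $N\le CA$ at $s=1$. H\"older's inequality gives $\psi'\le N^\lambda|N'|^{1-\lambda}$, so that
$$
(p|N'|/N)^{1-\lambda}\ge p^{1-\lambda}\psi'/N\ge\omega A/(2N)\ge c .
$$
Thus $z\partial_zG\ge cN$, and $|\alpha|\le C$ by (\ref{el3}). For $z\le1$, the bound on $\alpha$ follows from (\ref{zero}), which remains to be proved. By the compactness of $\cE$, the lower bound in (\ref{zero}) needs proof only for small $z$.

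Let $\rho<1$. The upper bounds follow from $G\le Cz^w$ and (\ref{om}). By (\ref{el3}), $W^2|\psi''|/\psi\to\omega_0(1-2\omega_0)>0$ as $z\to0$, uniformly on $\cE$. Since $|\psi''(2p)|\le p^{\lambda-1}|N'(p)|$, we get, for small $z$,
$$
p|N'(p)|\ge p^{2-\lambda}|\psi''(2p)|\ge cp^{-\lambda}\psi(p)\ge cz^w .
$$

Let $\rho=1$. Then $u(0+,z)=z^{1/2}$, so that $\Phi(0+,p)=p^2/4$. By (\ref{d2}), $\int x^2\mu_s=\lim_{z\to0}u^2/(2z)=1/2$ for all $s$, and $cz^{1/2}\le p\le Cz^{1/2}$ for $s,z\le1$. Consider
$$
R=\frac{p^2/4-\Phi}{p^3}=\frac1{p^3}\int\Big(\frac{y^2}2-y+1-e^{-y}\Big)\mu_s(dx),\qquad y=px .
$$
The integrand is comparable to $y^2(1-e^{-y})$. Hence H\"older's inequality and $\psi\le p/2$ give
$$
G\le\Big(\int x(1-e^{-px})m(dx)\Big)^\lambda\psi^{1-\lambda}\le CpR^\lambda .
$$
By (\ref{norm}), $\partial_sR\le G/(2p)\le CR^\lambda$, and $R(0+,p)=0$. So $R\le C$ and $G\le Cp$ for $s\le1$, and (\ref{om}) yields the upper bounds. Finally, $|N'|$ decreases in $p$. By compactness, $|N'|\ge c$ for $s=1$ and $z\le1$, so that $z\partial_zG\ge cp$. \hfill$\square$
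\end{proof}

\subsection{Uniqueness of the exponent and of the profile.}
The next two lemmas carry over the two arguments of \cite{ST}.

\begin{lemma}\label{cross}
Let $\mu_1,\mu_2\in\cM$ satisfy $\partial_z\omega_i<0$ on $(0,\infty)$ and $cz^\sigma\le\omega_0-\omega_i\le Cz^\sigma$ for small $z$. Suppose that $\omega_1(\infty)\le a_1$, and that $\alpha_1\le a_1$ and $\alpha_2\ge a_2$ everywhere. Then $a_2\le a_1$.
\end{lemma}
\begin{proof}
Suppose that $a_1<a_2$. Since $\omega_2>\alpha_2$, we have $h_*:=\omega_2(\infty)\ge a_2>\omega_1(\infty)$. For $h\in(h_*,\omega_0)$, define $z_i(h)$ by $\omega_i(z_i)=h$. Then $k(h):=z_2(h)/z_1(h)\to\infty$ as $h\downarrow h_*$.

Assume that $k(h)\ge k(h_0)$ for all $h\le h_0$. We claim that
\begin{equation}\label{slope}
-\frac{d\log z_2}{dh}\ge-\frac1\vartheta\,\frac{d\log z_1}{dh}>0\quad\mbox{at }h=h_0,\qquad \vartheta:=\frac{\omega_0-a_2}{\omega_0-a_1}\in(0,1).
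\end{equation}
The claim is not affected by a rescaling of $\mu_2$. So we may assume that $z_1(h_0)=z_2(h_0)=z_0$ and $u_1(z_0)=u_2(z_0)$. Then $\omega_2\ge\omega_1$ on $[z_0,\infty)$, and hence $u_2\ge u_1$ there. Define $p_i$ by $\Phi_i(p_i)=z_0$. Since $\Phi_i'=u_i(\Phi_i)$ and $u_1$ is increasing,
$$
f(y):=\psi_2(p_2+y)-\psi_1(p_1+y)\ge0,\qquad y\ge0 .
$$
Moreover, $f(0)=f'(0)=0$, because $\psi_i'(p_i)=h_0u_i(z_0)^2/z_0$. As $\cL$ involves only the past, this ordering on a half-line is sufficient to conclude that
$$
N_2(p_2)-N_1(p_1)=\cL f(0)\ge0,\qquad N_2'(p_2)-N_1'(p_1)=\gamma c_\lambda\int_0^\infty\frac{f(y)\,dy}{y^{2+\lambda}}\ge0 .
$$
Also, $W_1=W_2$ at $z_0$. Thus $|z\partial_z\log N_2|\le|z\partial_z\log N_1|$ at $z_0$. By the definition of $\alpha$, $z\partial_z\omega=(\omega-\alpha)z\partial_z\log N$. Therefore, at $z_0$,
$$
|z\partial_z\omega_2|\le\frac{h_0-a_2}{h_0-a_1}|z\partial_z\omega_1|\le\vartheta|z\partial_z\omega_1|,
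$$
which is (\ref{slope}). In particular, $dk/dh<0$ at $h_0$.

For any $h_1\in(h_*,\omega_0)$, the function $k$ attains its minimum on $(h_*,h_1]$. By the claim, it cannot do so at an interior point. So the minimum is at $h_1$, and (\ref{slope}) holds at every point. Integrating it, we get $z_2(h)\le Cz_1(h)^{1/\vartheta}$ as $h\uparrow\omega_0$. This is impossible, since both $z_i(h)$ are comparable to $(\omega_0-h)^{1/\sigma}$. \hfill$\square$
\end{proof}

\begin{lemma}\label{small}
Let $\mu_1,\mu_2\in\cM$ satisfy $\omega_i=a+\beta N_i$ with the same $a,\beta>0$. Suppose that $N_i=O(z^{-\eta})$ as $z\to\infty$, for some $\eta>0$. Then $A_2(z)\equiv A_1(z/k)$ for some $k>0$.
\end{lemma}
\begin{proof}
Clearly, $u_i\sim C_iz^a$ as $z\to\infty$, with $C_i>0$. Since $A_i\to0$, we have $a<\lambda/\gamma$. A rescaling with $\Lambda=1$ preserves the equation and multiplies $C_1$ by $k^{\lambda/\gamma-a}$, so we may assume that $C_1=C_2$. Put $v=\log(u_2/u_1)$ and $d(z_0)=\sup_{z\ge z_0}(|v|+|z\partial_zv|)$. Then $d(\infty)=0$. As $\omega_i\ge a$, formula (\ref{Nz}) shows that $|\log(N_2/N_1)|\le(\gamma+1/a)d(z_0)$ on $[z_0,\infty)$. Hence, for large $z_0$,
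$$
|z\partial_zv|=\beta|N_2-N_1|\le Cd(z_0)z^{-\eta},\qquad z\ge z_0 .
$$
Integrating from infinity, we obtain $d(z_0)\le Cd(z_0)z_0^{-\eta}$. So $v=0$ for large $z$, and $v\equiv0$ by analyticity. \hfill$\square$
\end{proof}

\subsection{A maximum principle for the intercept $\alpha$.}
For a function $f$ and a fixed $p>0$, define
$$
\zeta_f(r)=N(r)\int_p^r(f-f(p))\,d(1/N),
$$
$$
\cK f(p)=\gamma c_\lambda\int_p^\infty\Big(1+\frac{(2+\lambda)N(p)}{|N'(p)|(q-p)}\Big)\frac{\psi(q)}{(q-p)^{2+\lambda}}\int_p^q\zeta_f(r)\,dr\,dq .
$$
The operator $\cK$ is linear. If $f$ is continuous and $f\le f(p)$ on $[p,\infty)$, then $\cK f(p)\le0$, with equality only if $f$ is constant on $[p,\infty)$. By convexity, $1-N(q)/N(p)\le\min\{1,(q-p)|N'(p)|/N(p)\}$. So, for non-decreasing $f$,
\begin{equation}\label{Kb}
\cK f(p)\le C\int_p^\infty\psi(q)\frac{f(q)-f(p)}{(q-p)^{1+\lambda}}\,dq .
\end{equation}

\begin{lemma}\label{mp}
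Every solution of (\ref{norm}) satisfies $D\alpha=\cK\alpha$.
\end{lemma}
\begin{proof}
Fix $(s,p)$, and let $a_0,\beta_0$ be the values of $\alpha$ and $\omega'/N'$ at this point. The function $\zeta=\omega-a_0-\beta_0N$ vanishes at $p$ together with its derivative. Since $(\zeta/N)'=(\alpha-a_0)(1/N)'$, we have $\zeta=\zeta_\alpha$. By (\ref{T}) and (\ref{ev}),
\begin{equation}\label{S}
S:=D\omega-\beta_0DN=\cT\zeta+(\gamma a_0-\lambda+\gamma\beta_0M)N .
\end{equation}
As $D$ commutes with $\partial_z$, differentiation of $\alpha=\omega-N\partial_z\omega/\partial_zN$ gives $D\alpha=S-NS'/N'$ at $(s,p)$. The multiple of $N$ in (\ref{S}) does not contribute to this expression. Let $F(q)=\int_p^q\zeta$. It vanishes at $p$ to third order, so integrations by parts yield
$$
\cT\zeta(p)=\gamma c_\lambda\int_p^\infty\frac{\psi F\,dq}{(q-p)^{2+\lambda}},\qquad (\cT\zeta)'(p)=\gamma(2+\lambda)c_\lambda\int_p^\infty\frac{\psi F\,dq}{(q-p)^{3+\lambda}} .
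$$
This proves the lemma. \hfill$\square$
\end{proof}

\begin{lemma}\label{one}
The set $\cE$ has exactly one element. It satisfies $\omega=a+wsN$ with a constant $a>0$.
\end{lemma}
\begin{proof}
Let $V=|\log(sz^w)|$. We first show that, uniformly on $\cE$,
\begin{equation}\label{V}
DV>\cK V\quad\mbox{for } s=1,\ z\notin[z_-,z_+],
\end{equation}
with some $0<z_-<1<z_+$. For $q\ge p$ we have $q/p\le\Phi(q)/\Phi(p)\le(q/p)^2$, and (\ref{d1}) gives $\psi(q)\le Cq^\lambda\Phi(q)^{-\epsilon w}$. If $z>1$, then $DV=1$, while $\cK V\le Cz^{-\epsilon w}$ by (\ref{Kb}).

If $z\le1/4$, then $DV=-1$ and $p\le p_1/2$, where $\Phi(p_1)=1$. By compactness, $c\le p_1\le C$ and $N(2p_1)/N(p_1)\le1-c$. Write $V=V_1+V_2$, where $V_1=w\log^+(1/z)$ and $V_2=w\log^+z$. By (\ref{Kb}), $\cK V_2\le C$. Next, $\zeta_{V_1}\le0$, and $\zeta_{V_1}(r)\le-cV_1(p)$ for $r\ge2p_1$. Keeping only $q\in[3p_1,4p_1]$ in the definition of $\cK$, we get $\cK V_1\le-c\log(1/z)$. This proves (\ref{V}).

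Let $\eta>0$, and consider $\alpha-\eta V$ on $\cE\times(0,\infty)^2$. By Lemma \ref{ends}, scaling invariance and compactness, it attains its maximum at a point with $s=1$. If $z\notin[z_-,z_+]$ at this point, then $\eta DV=D\alpha=\cK\alpha\le\eta\cK V$, contrary to (\ref{V}). Letting $\eta\to0$, we conclude that $\alpha$ attains its supremum $a^*$ over $\cE\times(0,\infty)^2$, at a point with $s=1$. There $\cK\alpha=D\alpha=0$. So $\alpha(1,\cdot)=a^*$ on a half-line, and then everywhere by analyticity. Since $\alpha'=-N(\omega'/N')'$, this means that $\omega=a^*+\beta N$ at $s=1$, with a constant $\beta$. By Lemma \ref{ends}, $\omega_0-\omega=\beta G$ and $\beta>0$.

The same argument for $-\alpha$ gives an element of $\cE$ such that, at $s=1$, $\alpha$ is identically equal to its infimum $a_*$ over $\cE\times(0,\infty)^2$. By (\ref{zero}), Lemma \ref{cross} applies to these two measures and gives $a^*\le a_*$. Hence $\alpha$ is equal to one constant $a$ on $\cE\times(0,\infty)^2$, and $a=\omega(s,\infty)>0$.

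Thus each element of $\cE$ satisfies $\omega=a+\beta(s)N$, where $\beta=(\omega_0-a)/M>0$. Formula (\ref{S}) with $\zeta=0$ gives $\partial_s\beta=\gamma a-\lambda+\gamma\beta M=w$. Since $A\le2M$ and $A_0$ is unbounded, $\beta(0+)=0$. So $\beta=ws$. By Lemma \ref{small}, any two elements of $\cE$ satisfy $A_2(s,z)=A_1(s,z/k)$ with $k=k(s)$. As both functions are asymptotic to $z^w$ at $0$, we have $k=1$. Finally, $A$ determines $u$, and $u$ determines $\Phi$. \hfill$\square$
\end{proof}

\subsection{Proof of the convergence and of its converse.}
Let $\mu^\rho$ be the value of the unique element of $\cE$ at $s=(1-a)/w$. By (\ref{line}), it is a profile with exponent $\tau=1+1/(1-a)>2$. It has index $\rho$, and $\tau<1+\gamma$ by Lemma \ref{index}.

Let $\mu_0$ have index $\rho$. By Lemmas \ref{comp} and \ref{one}, the family (\ref{resc}) converges to the element of $\cE$ as $k\to\infty$. The function $k\mapsto\Lambda_k$ is continuous and tends to infinity. Since the shape is invariant under rescalings and continuous under narrow convergence, (i) follows.

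To prove (ii), return to the time $t$, and use the subscript $\pi$ for quantities computed with $\nu=\pi$. Differentiating $N(t,1/\ell)=M/2$ and using (\ref{Mdot}), we obtain
\begin{equation}\label{B}
\frac{\dot M}{M^2}=Q_{\pi_t}(0),\qquad \frac{\dot\ell}{\ell M}=B(\pi_t),\qquad B(\pi):=H_\pi(1)+\frac{Q_\pi(0)/2-Q_\pi(1)}{|N_\pi'(1)|}.
\end{equation}
By Lemma \ref{Q}, both functionals are continuous and positive on the set of shapes. Evaluating (\ref{B}) on the self-similar solution, we see that their values at the shape of $\mu^\rho$ are $(1+\gamma-\tau)/\hat M$ and $1/\hat M$, where $\hat M=(2+\rho-\tau)/(1+\rho)$. Thus (i) implies (ii).

Next, $\omega(s,z)$ decreases in $s$. For $R>0$ and $s=R/A_0(z)$, (\ref{el2}), (\ref{ev}) and (\ref{d1}) give
$$
0\le\omega(s,z)-\omega(\infty,z)\le2\int_s^\infty A\,ds'\le CR^{-\epsilon}.
$$
By (\ref{resc}) with $k=1/z$, $\omega(s,z)$ converges, as $z\to0$, to the value of $\omega$ at $(R,1)$ for the element of $\cE$. This value is $a+wRN(R,1)=a+O(R^{-\epsilon})$. Hence $\omega(\infty,z)\to a$ as $z\to0$.

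In the original variables, $\partial_t\log u=N$ at fixed $z$. The integral $\int_0^TN\,dt$ is unchanged by the normalization, so it is finite by (\ref{d1}). Therefore $u(t,z)$ increases to a finite limit $u(T,z)$, whose logarithmic derivative $\omega(\infty,z)$ is at most $1/2$ and tends to $a$ at $0$. Using $p=\int_0^zdy/u$, we conclude that $\psi(t,p)$ converges for each $p>0$. The limit $\psi(T,\cdot)$ is regularly varying at $0$ with index $a/(1-a)=\tau-2\in(0,1)$. By the continuity theorem for Laplace transforms, $\mu_t$ has a vague limit $\mu_T$, and $\psi(T,p)=\int(1-e^{-px})x\mu_T(dx)+O(p)$. Karamata's Tauberian theorem now gives (iii).

Conversely, suppose that $\pi_t\to\pi$ narrowly. By (\ref{eq}) and (\ref{B}), the function $\Phi_{\pi_t}(p)=\ell^\gamma M^{-1}\Phi(t,p/\ell)$ satisfies
$$
M^{-1}\partial_t\Phi_{\pi_t}=\psi_{\pi_t}H_{\pi_t}-B(\pi_t)\,p\,\psi_{\pi_t}+\big(\gamma B(\pi_t)-Q_{\pi_t}(0)\big)\Phi_{\pi_t}.
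$$
The right-hand side converges, and its limit is zero because $\int_0^TM\,dt=\infty$. So $x^{-\gamma}\pi/B(\pi)$ is a profile. By Lemma \ref{index}, it has an index $\rho\in(\lambda,1]$, and $\omega_\pi=\omega_0-\beta G_\pi$ with $\omega_0=\rho/(1+\rho)$ and some $\beta>0$.

Pass again to the normalized solution, and fix $0<\eta<\delta/(2\gamma)$. By (\ref{in}), $D\log(G/N)\ge\delta M$, and $\int_0^\infty M\,ds=\infty$. Thus $G/M$ increases to $1$ as $s\to\infty$, while for fixed $s$ it tends to $0$ as $z\to0$. Hence, for small $z$, there is a unique $s=s(z)$ with $G(s,z)=\eta M(s)$, and $s(z)\to\infty$ as $z\to0$. The convergence of the shapes gives $\omega(s(z),z)\to\omega_0-\beta\eta$. Moreover, $sG(s,z)\le\eta/\delta$ and $D(1/G)\le\gamma$, so that $G(s',z)\le2G(s,z)$ for $s'\le s$. Consequently,
$$
0\le\omega(0,z)-\omega(s,z)\le\int_0^sG\,ds'\le2\eta/\delta .
$$
As $\eta$ is arbitrarily small, $\omega(0,z)\to\omega_0$ as $z\to0$. So $\mu_0$ has index $\rho$, and Theorem \ref{main} is proved. \hfill$\square$

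\section*{Appendix}
Here we prove Lemma \ref{anom} by comparing $\mu^1$ with an explicit measure.

Let $\mu_1$ be the multiple of $x^{-2-b}e^{-x}dx$ for which $\psi=(1+p)^b-1$. It belongs to $\cM$ since $b<\lambda$. Put $n=(1+p)^{-b}\in(0,1)$, $j=1/b-1>1$ and $\theta=b/(\lambda-b)\le1$. Then $N$ is a multiple of $n^{1/\theta}$. From $\Phi=b^{-1}\int_0^\psi v(1+v)^jdv$ we obtain
$$
\omega=\int_0^1r\,(r+(1-r)n)^j\,dr .
$$
Hence $\partial_z\omega<0$, $\omega(\infty)=b/(1+b)$, and $1/2-\omega$ is comparable to $z^{1/2}$ near $z=0$. Furthermore,
$$
\alpha=\omega-\theta n\,\partial_n\omega=\int_0^1r^{j+1}J\Big(\frac{(1-r)n}r\Big)dr,\qquad J(v)=(1+v)^{j-1}\big(1-(j\theta-1)v\big).
$$
Here $j\theta-1=(1-\lambda)/(\lambda-b)>0$. On $[0,\infty)$, the function $J$ is maximal at $v=(1-\theta)/(j\theta-1)$, and
$$
1=J(0)\le\max J=\theta\Big(\frac{1-2b}{1-\lambda}\Big)^{j-1}.
$$
Since $\int_0^1r^{j+1}dr=b/(1+b)$, both $\alpha$ and $\omega(\infty)$ are at most $\bar a(b)$. Lemma \ref{cross}, applied with $\mu_2=\mu^1$ and $\omega_0=\sigma=1/2$, yields $(\tau-2)/(\tau-1)\le\bar a(b)$.

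At $b=\lambda/2$ we have $\bar a=\lambda/(2+\lambda)$ and $\partial_b\log\bar a=1/(b(1+b))>0$. Taking $b$ slightly smaller than $\lambda/2$, we get $(\tau-2)/(\tau-1)<\lambda/(2+\lambda)$, that is, $\tau<2+\lambda/2=(3+\gamma)/2$. \hfill$\square$

\end{document}
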